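\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\begin{document}
\title{Rigidity of the monodromy of the mapping class group for plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Pi(d)$ be the mapping class group for plane curves of degree $d$.
For $d\ge 160$ and $h\le 2^{d^2/500}$ we prove that every homomorphism from $\Pi(d)$ to the
mapping class group of genus $h$ either has finite cyclic image or is, up to a diffeomorphism,
the monodromy of the universal plane curve. It follows that in this range of genera the universal
plane curve is the only non-isotrivial family of curves over the space of non-singular plane curves.
For odd $d$ both statements fail in a genus smaller than $2^{d^2}$.
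\end{abstract}

\noindent \textbf{Introduction.}\\
We write $\Gamma_h$ for the mapping class group of the closed oriented surface $\Sigma_h$ of genus $h$.

In \cite{Ku} Y.\ Kuno attached to each degree $d$ a group $\Pi(d)$, \textit{the mapping class group
for plane curves}, together with a monodromy homomorphism $\rho\colon\Pi(d)\rightarrow\Gamma_g$,
$g=\frac12(d-1)(d-2)$. He computed the abelianization of $\Pi(d)$ and proved that the pull back of Meyer's
signature class is rationally zero. M.\ L\"onne \cite{L} gave a finite presentation of the
fundamental group of the space of non-singular plane curves, and N.\ Salter \cite{Sa} proved that the image of
$\rho$ has finite index. For $d\ge4$ the signature class survives on all subgroups of finite index, so the kernel
of $\rho$ is infinite. Thus $\Pi(d)$ is much larger than its image, and one may ask whether it acts on surfaces in
any other way. Equivalently: can one attach to a plane curve, continuously, a Riemann surface
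other than the curve itself?

The answer given here is that one cannot, until the genus is exponentially large.
Our main results are Theorem \ref{thm:main} and Theorem \ref{thm:family}. Let $d\ge160$ and
$2\le h\le 2^{d^2/500}$. The first says that
\textit{a homomorphism $\Pi(d)\rightarrow\Gamma_h$ has finite cyclic image unless $h=g$ and it is
conjugate to $\rho$ by a diffeomorphism}. The second is the corresponding uniqueness theorem
for algebraic families of curves. Unramified covers of the universal curve give other homomorphisms, and for
odd $d$ they show that the exponent $d^2$ is of the right order. We have not optimized the numbers $160$
and $500$, and we prove nothing about smaller degrees.

The closest earlier results concern the full mapping class group. Homomorphisms
$\Gamma_g\rightarrow\Gamma_h$ were classified by J.\ Aramayona and J.\ Souto \cite{AS} for $h$ up to about $2g$,
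and by R.\ De Pool \cite{DP} for $h\le 3\cdot2^{g-3}$. De Pool and Souto \cite{DS} deduced the rigidity of
holomorphic maps between moduli spaces in the latter range. For braid groups there are classifications in a linear
range by F.\ Castel \cite{Ca} and by L.\ Chen and A.\ Mukherjea \cite{CM}. For the general problem see B.\ Farb \cite{F}.
The results on $\Gamma_g$ do not apply to $\Pi(d)$: it is part of our theorem that a homomorphism with
infinite image kills the kernel of $\rho$. The braid subgroups of $\Pi(d)$ that we use reach only genera close to $g$.

Most of our work therefore goes into showing that $h=g$. An averaging argument shows that certain large
subgroups have no unitary representations below an exponential dimension. Two such commuting subgroups must
then act on disjoint parts of $\Sigma_h$. This forces the homology of $\Sigma_h$ to be built from the reflection
representations studied by J.\ Carlson and D.\ Toledo \cite{CT}. Finally the Lefschetz formula, applied to
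automorphisms of the Fermat curve, leaves room for only one of them, the homology of the plane curve.

Some devices are borrowed. Commuting elements permuted by conjugation are the totally symmetric sets of
K.\ Kordek and D.\ Margalit \cite{KM}. The comparison of the images of the operators $t-1$ in section 4 follows
I.\ Sysoeva's work on braid groups \cite{Sy}. The passage from homology to the Torelli group is as in
J.\ Franks and M.\ Handel \cite{FH}. The facts about mapping class groups that we quote are listed in the Appendix.

\section{Definitions}
We fix $d\ge160$ and put $g=\frac12(d-1)(d-2)$ and $\omega=e^{2\pi\sqrt{-1}/d}$.
Representations are complex and finite dimensional.

Let $\mathbb{P}(d)$ be the projective space of plane curves of degree $d$, let $D$ be the locus of singular curves,
and let $\mathcal{F}\rightarrow\mathbb{P}(d)\setminus D$ be the universal curve. Set
$$G=\pi_1(\mathbb{P}(d)\setminus D).$$
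The group $\Pi(d)$ is the fundamental group of the Borel construction $(\mathbb{P}(d)\setminus D)_{PGL(3)}$.
It is a quotient of $G$, so it is enough to study homomorphisms from $G$. We denote the monodromy
$G\rightarrow\Gamma_g$ of $\mathcal{F}$ also by $\rho$. A meridian of $D$ is called a \textit{lasso}; $\rho$ maps
it to a Dehn twist. The abelianization of $G$ is $\mathbb{Z}/3(d-1)^2\mathbb{Z}$ \cite[Proposition 4.6]{Ku}.

Let $A\subset SL(3;\mathbb{C})$ be the finite group of matrices which act on the affine plane $z=1$ by
$$(x,y)\mapsto(\zeta x,\zeta'y)\quad\text{or}\quad(x,y)\mapsto(\zeta y,\zeta'x),\qquad \zeta^d=\zeta'^d=1.$$
We call an element of the first kind \textit{diagonal of type} $(\zeta,\zeta')$. The elements
$$\gamma_j={\rm diag}(\omega^j,\omega^{-j},1),\qquad j\in\mathbb{Z}/d\mathbb{Z},$$
are commutators in $A$.

Let $\mathcal{A}$ be the space of polynomials $F(x,y)$ of degree $d$ whose leading form lies in a small
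$A$-invariant ball around $x^d+y^d$. Let $\mathcal{A}^{\circ}$ be the set of those for which $0$ is a regular value.
We take the base point $F_0=x^d+y^d+1$, which is fixed by $A$, and set $\widehat{G}=\pi_1(\mathcal{A}^{\circ})$.
Since $SL(3;\mathbb{C})$ is simply connected, $G$ is also the fundamental group of
$(\mathbb{P}(d)\setminus D)_{SL(3;\mathbb{C})}$. Hence the stabilizer of the Fermat curve in $SL(3;\mathbb{C})$
maps to $G$, and homogenization of polynomials gives a homomorphism
$$\widehat{G}\rtimes A\rightarrow G.$$

Let $\Delta$ be the graph with vertex set $\{1,\ldots,d-1\}^2$ in which two vertices are adjacent if their
difference is $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,1)$. It is the 1-skeleton of a triangulated square.
The vertex $(i,j)$ lies in column $i$ and row $j$. Two vertices are \textit{separated} if their distance in $\Delta$ is
at least $2$, and \textit{far} if it is at least $10$.

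\section{The generators}
We use the following part of L\"onne's presentation of $G$.

\begin{thm}[\cite{L}]
\label{thm:L}
There are a Morse polynomial $F\in\mathcal{A}$ and a distinguished system of paths to its $(d-1)^2$ critical values,
indexed by the vertices of $\Delta$, with the following properties. The corresponding lassos $t_a$ in the line
$\{F-c\}_{c\in\mathbb{C}}$ generate $\widehat{G}$, their images generate $G$, and\\
{\rm (R1)} $t_at_b=t_bt_a$ if $a$ and $b$ are separated,\\
{\rm (R2)} $t_at_bt_a=t_bt_at_b$ if $a$ and $b$ are adjacent,\\
{\rm (R3)} $t_at_bt_ct_a=t_bt_ct_at_b$ if $\{a,b,c\}$ is a triangle with $c=a+(1,1)$.
\end{thm}

The further relations of $G$ will not be needed. Given (R2), the relation (R3) is equivalent to each of
\begin{equation}
\label{eq:tri}
[t_c,t_at_bt_a^{-1}]=1,\qquad [t_a,t_bt_ct_b^{-1}]=1,\qquad [t_b,t_ct_at_c^{-1}]=1.
\end{equation}
All the $t_a$ are conjugate. For $\lambda\in\mathbb{C}^*$, the linking number with the discriminant gives a
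character of $\widehat{G}\rtimes A$ which sends every $t_a$ to $\lambda$.

\begin{lem}
\label{lem:conj}
$(1)$ Let $\Delta'\subset\Delta$ be a rectangle with at least five rows and five columns. The ordered pairs $(t_a,t_b)$
with $a,b\in\Delta'$ adjacent are all conjugate in the group generated by the $t_v$, $v\in\Delta'$.\\
$(2)$ The ordered pairs $(t_a,t_b)$ with $a,b$ separated are all conjugate.\\
$(3)$ The ordered quadruples $(t_a,t_b,t_c,t_e)$ with $a,b,c,e$ mutually far are all conjugate.
\end{lem}
\begin{proof}
If $a,b$ are adjacent, conjugation by $t_at_bt_a$ exchanges $t_a$ and $t_b$. If moreover $c$ is adjacent to $b$ and
separated from $a$, then $t_at_bt_c$ conjugates $(t_a,t_b)$ to $(t_b,t_c)$. With these moves an edge can be
reversed, pushed along a line, brought off the boundary, and turned in any direction. This proves (1).

In a tuple of mutually separated vertices we may slide one vertex $a$ to a neighbor $a'$ which is separated from
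the others, by conjugating with $t_at_{a'}t_a$. Now delete from $\Delta$ some mutually far vertices and their neighbors.
What remains is connected, except that $(2,d-2)$ and $(d-2,2)$ each cut off a single corner.
So two tuples of at most four mutually far vertices can both be slid, one vertex at a time, to a third such tuple
far from both. This proves (3). A separated pair can be slid to a far pair: if one of its members is a corner,
move the other one. This proves (2).
\end{proof}

\section{Unitary representations of small dimension}
The exponential bound in our theorems comes from the next lemma.

\begin{lem}
\label{lem:tree}
Let $T$ be a finite tree having $n\ge3$ leaves $u_1,\ldots,u_n$ whose neighbors $w_1,\ldots,w_n$ have valency two.
Suppose that to each vertex of $T$ is assigned a unitary operator on a space of dimension less than $2^{n/13}$,
and that these operators satisfy {\rm (R1)} and {\rm (R2)} for the graph $T$. Then they are all equal.
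\end{lem}
\begin{proof}
We use the same letter for a vertex and for its operator.

\noindent\textbf{Step 1.} The path from $u_i$ to $u_j$ gives a representation of a braid group. The half twist on all
its strands exchanges $u_i$ and $u_j$. The path contains no other $w_l$, so this element commutes with the other $u_l$.
Thus every permutation of the commuting operators $u_1,\ldots,u_n$ is realized by a unitary conjugation.

\noindent\textbf{Step 2.} For every subtree $S$ there is an $s\in\langle S\rangle$ which, for each $c\in S$, is conjugate
to $c$ by an element of $\langle S\setminus\{c\}\rangle$. We argue by induction. Let $e$ be a leaf of $S$ with neighbor $c_0$,
let $s'$ be the element for $S\setminus\{e\}$, and put $s=es'e^{-1}$. Only the case $c=e$ needs checking. We have
$s'=xc_0x^{-1}$ with $x$ commuting with $e$, and therefore $s=xc_0^{-1}e\,c_0x^{-1}$.

Take $S=T\setminus\{u_1,\ldots,u_n,w_n\}$. Then $s$ commutes with $u_n$ and satisfies the braid relation with each of
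$u_1,\ldots,u_{n-1}$. The same is true of
$$s_I=u_Is\,u_I^{-1},\qquad u_I=\prod_{j\in I}u_j,\quad I\subset\{1,\ldots,n-1\}.$$
For $j\notin I$, $j<n$, the braid relation gives
\begin{equation}
\label{eq:uj}
u_j=s_I\,s_{I\cup\{j\}}\,s_I^{-1}.
\end{equation}

\noindent\textbf{Step 3.} Let $v$ run over an orthonormal basis of common eigenvectors, $u_jv=\lambda_j(v)v$.
Let $\delta(v)$ be the diameter of $\{\lambda_1(v),\ldots,\lambda_n(v)\}$ and put $\alpha_I(v)=\|(s_I-u_n)v\|$.
The equation (\ref{eq:uj}) remains true if $u_j$, $s_I$ and $s_{I\cup\{j\}}$ are each multiplied by $u_n^{-1}$.
So the triangle inequality gives
$$|\lambda_j(v)-\lambda_n(v)|^2\le\bigl(2\alpha_I(v)+\alpha_{I\cup\{j\}}(v)\bigr)^2
\le5\bigl(\alpha_I(v)^2+\alpha_{I\cup\{j\}}(v)^2\bigr).$$
Average over all $I$ not containing $j$. Since $\delta(v)\le2\max_j|\lambda_j(v)-\lambda_n(v)|$, we find that
$\delta(v)^2$ is at most $40$ times the mean of $\alpha_I(v)^2$ over all $I$.

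The sum $\sum_v\alpha_I(v)^2$ is the square of the Hilbert--Schmidt norm of $s_I-u_n$. The pair $(s_I,u_n)$ is
conjugate to $(u_1,u_n)$, hence by Step 1 to every $(u_i,u_j)$, $i\neq j$. Let $n-e(v)$ be the largest multiplicity of a value in the
sequence $\lambda_1(v),\ldots,\lambda_n(v)$. Then
\begin{equation}
\label{eq:avg}
\sum_v\delta(v)^2\le\frac{40}{n(n-1)}\sum_v\sum_{i\neq j}|\lambda_i(v)-\lambda_j(v)|^2
\le\sum_v\frac{80\,e(v)}{n}\,\delta(v)^2.
\end{equation}

Put $e_0=\lceil n/80\rceil\le n/3$ and suppose that $e(v)\ge e_0$ for some $v$. Then some set of values occupies between
$e_0$ and $n-e_0$ places of the sequence. So the sequence has at least
$\binom{n}{e_0}\ge(n/e_0)^{e_0}\ge80^{n/80}>2^{n/13}$ distinct rearrangements. By Step 1 all of them occur as joint eigenvalues,
which contradicts the bound on the dimension. Hence $e(v)<n/80$ for all $v$, and (\ref{eq:avg}) forces $\delta(v)=0$.

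Thus $u_1=u_n$, and $u_1$ commutes with $w_1$. Two elements which both commute and satisfy the braid relation are equal, so $u_1=w_1$.
The same reasoning propagates the equality along the tree.
\end{proof}

\begin{prop}
\label{prop:gap}
Let $\Delta'\subset\Delta$ be a rectangle with $d-1$ rows and at least $(d-3)/2$ columns. Let $K\subset G$ be generated
by the $t_a$, $a\in\Delta'$, and let $H=[K,K]$. Then every unitary representation of $H$ of dimension at most
$84\cdot2^{d^2/500}$ is trivial. In particular $H$ is perfect, and it acts trivially on every set with at most this number of elements.
\end{prop}
\begin{proof}
Number the columns of $\Delta'$ from $1$ to $m$, and put $p=\lfloor m/3\rfloor$ and $r=\lfloor(d-2)/5\rfloor$.
Let $T$ be the full subgraph on the vertices $(i,j)$ with $1\le i\le3p$ and $1\le j\le5r-1$ which satisfy
$$\begin{array}{ll}
i\not\equiv1\bmod3 & \text{if }j\equiv1\bmod5,\\
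i\not\equiv0\bmod3 & \text{if }j\equiv2\bmod5,\\
i\equiv1\bmod3 & \text{if }j\equiv3,4\bmod5,\\
i=1 & \text{if }j\equiv0\bmod5.
\end{array}$$
Its first two rows form the path $(1,2),(2,2),(2,1),(3,1),(4,2),(5,2),\ldots$, and a vertical path of length two rises from each
$(3k+1,2)$. This pattern repeats with period five, and the vertex $(1,5)$ joins $(1,4)$ to $(2,6)$. So $T$ is a tree. The vertices with
$j\equiv4\bmod5$ and $i>1$ are leaves as in Lemma \ref{lem:tree}, and their number is
$$n=(p-1)r\ge\frac{(d-13)(d-6)}{30}.$$
For $d\ge160$ we have $2^{n/13}>84\cdot2^{d^2/500}$.

Let $o\in\Delta'$ be a vertex in the top row; it is separated from $T$. The elements $t_at_o^{-1}$, $a\in T$, lie in $H$ and
satisfy (R1) and (R2). By Lemma \ref{lem:tree} the representation kills $t_at_b^{-1}$ for an edge $\{a,b\}$ of $T$.
By Lemma \ref{lem:conj} (1) the normal closure of this element in $K$ is $H$. Since $K=H\langle t_o\rangle$ and $t_o$ commutes with
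$t_at_b^{-1}$, its normal closure in $H$ is also $H$.
\end{proof}

\section{Local representations}
For a representation $V$ of $\widehat{G}$ we write $X_a=t_a-1$ and $U_a=X_aV$.

\begin{dfn}
$V$ is called local if $X_aX_b=0$ whenever $a$ and $b$ are separated.
\end{dfn}

For adjacent $a$ and $b$, the relation (R2) reads
\begin{equation}
\label{eq:braid}
t_aX_a+X_aX_bX_a=t_bX_b+X_bX_aX_b,
\end{equation}
and the image of this operator lies in $U_a\cap U_b$.

\begin{prop}
\label{prop:unique}
Let $V$ be an irreducible local representation of dimension greater than one, and let $q$ be an eigenvalue of $t_a$ on $U_a$.
Then $\dim U_a=1$, and $V$ is determined by $q$ up to isomorphism.
\end{prop}
\begin{proof}
If $a,b$ are far, every vertex is separated from one of them, so $U_a\cap U_b$ consists of invariant vectors and is zero.
By Lemma \ref{lem:conj} (2), $U_a\cap U_b=0$ for all separated pairs.

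An interior vertex $b$ has three mutually separated neighbors $a$, $c$, $c'$. Let $v\in U_a\cap U_b$. Then $t_cv=v$, and
$t_bt_c$ conjugates $t_b$ to $t_c$. Hence $t_bv=t_bt_cv\in U_c$. Likewise $t_bv\in U_{c'}$, so $v=0$.
By Lemma \ref{lem:conj} (1), $U_a\cap U_b=0$ for all adjacent pairs too.

For adjacent $a,b$ let $\varphi_{ba}\colon U_a\rightarrow U_b$ be the restriction of $X_b$. Both sides of (\ref{eq:braid}) vanish, so
\begin{equation}
\label{eq:back}
\varphi_{ab}\varphi_{ba}=-t_a|_{U_a}.
\end{equation}
Thus $\varphi_{ba}$ is an isomorphism, and it intertwines $t_a$ and $t_b$.

Let $\{a,b,c\}$ be a triangle as in (R3). Some vertex outside it is adjacent to exactly one of $a,b,c$: take the right neighbor of
the lowest vertex in its right column, or the left neighbor of the highest vertex in its left column.
Applying the operator $X$ of that vertex, we see that the sum $U_a+U_b+U_c$ is direct. By (\ref{eq:tri}) the operators $X_c$ and
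$t_aX_bt_a^{-1}$ commute. Their product has image in $U_c\cap(U_a+U_b)=0$. So $X_ct_a$ vanishes on $U_b$, that is,
\begin{equation}
\label{eq:hol}
\varphi_{cb}=-\varphi_{ca}\varphi_{ab}.
\end{equation}

Restrict the maps $\varphi$ to the $q$-eigenspaces. The triangulated square is simply connected. So by (\ref{eq:back}) and (\ref{eq:hol}),
the composite along any closed path is a scalar which depends only on the path and on $q$. Transporting one eigenvector
along a fixed spanning tree of $\Delta$, we obtain non-zero vectors $e_a\in U_a$ with $X_ae_b=m_{ab}e_a$ for all $a,b$, where the
matrix $(m_{ab})$ depends only on $q$. Their span is invariant, hence equal to $V$, and $U_a=\mathbb{C}e_a$.
As $V$ has no invariant vectors, $\sum_bx_be_b=0$ if and only if $\sum_bm_{ab}x_b=0$ for all $a$. So $(m_{ab})$ determines $V$.
\end{proof}

We call $q$ the \textit{parameter} of $V$. Next we realize each parameter geometrically.
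This is the twisted Picard--Lefschetz theory of \cite{P} and \cite{Gi}.

\begin{prop}
\label{prop:Pq}
For each $q\in\mathbb{C}^*$ there is a representation $P_q$ of $\widehat{G}\rtimes A$ whose restriction to $\widehat{G}$ is irreducible and
local with parameter $q$. On diagonal elements of type $(\zeta,\zeta')$ it is the sum of the characters
$$\zeta^k\zeta'^{\,l},\qquad 0<k,l<d,\quad\omega^{k+l}\neq q',$$
where $q'$ is $q$ or $q^{-1}$ according to orientation conventions.
\end{prop}
\begin{proof}
Let $\mathcal{L}$ be a rank one local system on $\mathbb{C}^*$. For $F\in\mathcal{A}^{\circ}$ and small $\varepsilon>0$ put
$$E(F)=H_2\bigl(\{F\neq0\},\{0<|F|\le\varepsilon\};F^*\mathcal{L}\bigr).$$
All level curves of all $F\in\mathcal{A}$ are transverse to the line at infinity. So these spaces form an $A$-equivariant local system on
$\mathcal{A}^{\circ}$, that is, a representation $E$ of $\widehat{G}\rtimes A$.

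The Lefschetz thimbles over the paths of Theorem \ref{thm:L} form a basis $\{e_a\}$ of $E$. The lasso $t_a$ changes a cycle only over a small disk
around one critical value, so $X_aE\subset\mathbb{C}e_a$. It preserves its own vanishing cycle, so it multiplies $e_a$ by the monodromy of
$\mathcal{L}$ or by its inverse. We choose $\mathcal{L}$ so that $t_ae_a=qe_a$.

The polynomial $x^d+y^d+c$ has only one critical point. So $E(F_0)$ is the first homology of the Milnor fiber of $x^d+y^d$, tensored with a stalk
of $\mathcal{L}$. By \cite{P} it is the sum of the characters $\zeta^k\zeta'^{\,l}$, $0<k,l<d$, each taken once.
The loop $\sigma$ given by $|c|=1$ acts on the summand $(k,l)$ by $(\omega^{k+l}/q')^{\pm1}$. This loop is conjugate to the product of all the
$t_a$ in their distinguished order. Since the $e_a$ are independent, a vector fixed by that product is fixed by each $t_a$.
Hence $E^{\widehat{G}}=\ker(\sigma-1)$, and $P_q=E/E^{\widehat{G}}$ has the stated characters. In particular $X_a\neq0$.

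For separated $a,b$ the image of $X_aX_b=X_bX_a$ lies in $\mathbb{C}e_a\cap\mathbb{C}e_b=0$, so $E$ is local. For adjacent $a,b$ both sides of
(\ref{eq:braid}) vanish for the same reason, so $X_be_a\neq0$. A subrepresentation not contained in $E^{\widehat{G}}$ therefore contains one
$e_a$, and then all of them. So $P_q$ is irreducible.
\end{proof}

\begin{cor}
\label{cor:trace}
Let $V$ be an irreducible representation of $G$ of dimension greater than one. Suppose that for some $\lambda\in\mathbb{C}^*$ the operators
$\lambda^{-1}t_a$ form a local representation of $\widehat{G}$, with parameter $q$. Then $q^d=1$, and for $2j\not\equiv0\bmod d$ we have
$${\rm tr}(\gamma_j|V)=\begin{cases}2&\text{if }q=1,\\1+q^j+q^{-j}&\text{if }q\neq1.\end{cases}$$
Moreover $\dim V\ge2g$, with equality if $q=1$.
\end{cor}
\begin{proof}
By the two propositions and Schur's lemma, $V\cong P_q\otimes\chi$ for a character $\chi$ of $\widehat{G}\rtimes A$.
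We have $|\chi|=1$ on $A$, and $\chi(\gamma_j)=1$ because $\gamma_j$ is a commutator.

In the stabilizer of the Fermat curve, an element of type $(\omega,1)$ is conjugate to one of type $(\omega^{-1},\omega^{-1})$, by exchanging
$x$ and $z$. So they have the same trace on $V$. If $q^d\neq1$, no character is omitted in Proposition \ref{prop:Pq}, and the two traces
have absolute values $d-1$ and $1$. Hence $q'=\omega^m$ for some $m$.

The sum of $\omega^{j(k-l)}$ over all $0<k,l<d$ is $1$. Its sum over the whole line $k+l\equiv m$ in $(\mathbb{Z}/d\mathbb{Z})^2$ is $0$.
The omitted characters are the points of this line other than $(0,m)$ and $(m,0)$, and these two points coincide exactly when $q=1$.
This gives the trace and the dimension.
\end{proof}

\section{Systems of simple closed curves}
Dehn twists $T_c$ are taken with the handedness of $\rho(t_a)$. By a \textit{$\Delta$-system} we mean a family $(c_a)_{a\in\Delta}$ of isotopy
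classes of simple closed curves on $\Sigma_g$ such that $c_a$ and $c_b$ meet once for adjacent $a,b$, and the twists $T_{c_a}$ satisfy
(R1), (R2) and (R3). For separated $a,b$ the curves are then disjoint.

\begin{prop}
\label{prop:system}
Given two $\Delta$-systems $(c_a)$ and $(c'_a)$, there is exactly one element of $\Gamma_g$ which takes $c'_a$ to $c_a$ for all $a$.
\end{prop}
\begin{proof}
Homology has rational coefficients in this proof. The $2g$ curves in the first $d-2$ columns form a basis of $H_1(\Sigma_g)$.
Indeed, given a non-trivial linear combination of them, take the lowest vertex $a$ occurring in the rightmost column that occurs.
The combination has non-zero intersection number with $c_{a+(1,0)}$.

Let $I$ be a set of vertices in these columns. We call a compact connected subsurface $S$ \textit{adapted} to $I$ if it contains the curves
$c_a$, $a\in I$, and they form a basis of $H_1(S)$. Then $H_1(S)$ injects into $H_1(\Sigma_g)$, so $\Sigma_g\setminus S$ is connected.
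It is not a disk if $|I|<2g$.

\noindent\textbf{Step 1.} Let $I=\{1,2\}^2$. By (\ref{eq:tri}) the three curves $c_{(2,1)}$, $c_{(1,2)}$ and $T_{c_{(1,1)}}^{-1}(c_{(2,2)})$ are
mutually disjoint, and each meets $c_{(1,1)}$ once. Orient $c_{(1,1)}$ so that it meets them in this cyclic order, and do the same for the second
system. The regular neighborhoods of the two configurations are then identified by an orientation preserving diffeomorphism. They are adapted,
so their complements are connected and the diffeomorphism extends to $\Sigma_g$. Thus we may assume $c_a=c'_a$ for $a\in I$.

\noindent\textbf{Step 2.} We enlarge $I$ one vertex at a time. We first add rows of length two, each from left to right, until the first two columns
are complete. Then we add the other columns, each from bottom to top. Suppose $c_a=c'_a$ for $a\in I$, and let $w$ be the next vertex.
We describe the case of a row; the case of a column is its transpose.

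If $w=(1,j)$, its only neighbor in $I$ is $y=(1,j-1)$. If $w=(i,j)$ with $i\ge2$, its neighbors in $I$ are $y=(i-1,j-1)$,
$x_1=(i-1,j)$ and $x_2=(i,j-1)$. By (\ref{eq:tri}) both $c_w$ and $c'_w$ are disjoint from $b_k=T_{c_y}^{\pm1}(c_{x_k})$, $k=1,2$, for suitable signs.
Let $\mathcal{E}$ consist of $b_1$ and $b_2$, if $i\ge2$, and of the $c_a$ with $a\in I$ separated from $w$.
Together with $c_y$ these curves span the same homology as the $c_a$, $a\in I$.

The union of the curves in $\mathcal{E}$ is connected. For, the vertices of $I$ separated from $w$ span a connected graph, and $b_1$ and $b_2$ have odd
intersection number with $c_{(i-1,j-2)}$ and $c_{(i,j-2)}$ respectively. Represent all curves by geodesics of a hyperbolic metric, and let $N$ be a
regular neighborhood of this union. It misses $c_w$ and $c'_w$.

\noindent\textbf{Step 3.} Suppose that $w$ is not in the last column, and let $S$ be adapted to $I$. We may assume that $N$ lies in the interior of $S$ and
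that $c_w$ and $c'_w$ meet $S$ in essential arcs. We have $\dim H_1(S,N)\le1$, and a component $Q$ of $S\setminus N$ which meets $\partial S$
contributes $-\chi(Q)$ to this dimension. So these components are annuli, except for at most one pair of pants $P$, and all the arcs lie in $P$.

If $P$ has one boundary circle on $\partial S$, it contains up to isotopy only one essential arc $\alpha$ with ends on $\partial S$.
If it has two, it contains the arc $\alpha$ joining them, and two further arcs, each of which cuts off from $S$ an annulus containing a copy of $\alpha$.
Since $c_w$ meets $c_y$ once, one arc of $c_w\cap S$ meets $c_y$ once and the others miss $c_y$. The first arc does not separate $S$, so it is $\alpha$.
But then $c_y$, which is not parallel to $\partial S$, meets every arc in our list. Hence $c_w\cap S$ is the single arc $\alpha$.
The same holds for $c'_w$, and after an isotopy $c_w\cap S=c'_w\cap S$.

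Adding to $S$ a band along $c_w$ gives a surface adapted to $I\cup\{w\}$, and likewise for the second system. So the arcs $c_w\setminus S$ and
$c'_w\setminus S$ are both non-separating in $\Sigma_g\setminus S$, and they have the same end points. By the classification of surfaces there is a
diffeomorphism which is the identity on $S$ and takes $c'_w$ to $c_w$.

\noindent\textbf{Step 4.} If $w$ is in the last column, then $\dim H_1(\Sigma_g,N)\le1$. So $\Sigma_g\setminus N$ consists of disks and at most one
annulus, and $c_w$ and $c'_w$ are both the core of this annulus. This proves the existence.

Finally let $\tau\in\Gamma_g$ fix every $c_a$. These curves have connected union and span the homology, so they fill $\Sigma_g$ and $\tau$ has finite order.
Realize $\tau$ by a hyperbolic isometry. It fixes the three points of the geodesic $c_{(1,1)}$ found in Step 1. So it fixes this geodesic pointwise, and $\tau=1$.
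\end{proof}

\section{Main theorems}
Recall that $d\ge160$. In this section $h$ is an integer with $2\le h\le2^{d^2/500}$.

\begin{thm}
\label{thm:main}
Let $\phi$ be a homomorphism from $\Pi(d)$, or from $G$, to $\Gamma_h$. Then one of the following holds.\\
$(1)$ The image of $\phi$ is cyclic, of order dividing $3(d-1)^2$.\\
$(2)$ $h=g$, and $\phi=f\rho f^{-1}$ for a diffeomorphism $f$ of $\Sigma_g$, which may reverse the orientation.
\end{thm}

\begin{thm}
\label{thm:family}
Let $\mathcal{C}\rightarrow\mathbb{P}(d)\setminus D$ be a smooth projective family of connected curves of genus $h$.
Then either all its fibers are isomorphic, or $\mathcal{C}$ is isomorphic to $\mathcal{F}$ over $\mathbb{P}(d)\setminus D$.
\end{thm}

We fix a homomorphism $\phi\colon G\rightarrow\Gamma_h$ and let $G$ act through it on $M=H_1(\Sigma_h;\mathbb{C})$.
The proof of Theorem \ref{thm:main} needs three lemmas.

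\begin{lem}
\label{lem:disjoint}
If each of $a,b$ is far from each of $c,e$, then $(t_a-t_b)(t_c-t_e)=0$ on $M$.
\end{lem}
\begin{proof}
Deleting a middle column of $\Delta$ leaves two rectangles $\Delta^+$ and $\Delta^-$ as in Proposition \ref{prop:gap}.
The corresponding perfect groups $H^+$ and $H^-$ commute with each other. Let $\mathcal{M}$ be a maximal multicurve, possibly empty, which is
invariant under $\phi(H^+H^-)$. By Proposition \ref{prop:gap} both groups fix each curve of $\mathcal{M}$ with its orientation, and each component $R$ of
$\Sigma_h\setminus\mathcal{M}$. Let $H^{\pm}_R$ be their images in the mapping class group of the punctured surface $R$.
The group $H^+_RH^-_R$ is irreducible, by maximality.

If $H^{\pm}_R$ is finite, its order is at most $84h$ by (A1), so it is trivial by Proposition \ref{prop:gap}.
Suppose $H^+_R\neq1$. Then it is an infinite normal subgroup of $H^+_RH^-_R$, so by (A2) it contains a pseudo-Anosov class and
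$H^-_R$ is virtually cyclic. A perfect virtually cyclic group is finite, so $H^-_R=1$. Thus on each $R$ one of the two groups acts trivially.

An element $x^-\in H^-$ acts by a product of twists along $\mathcal{M}$ and of diffeomorphisms supported in the components with $H^-_R\neq1$.
So $(x^--1)M$ lies in the span of the classes of the curves of $\mathcal{M}$ and of the homology of these components. All these classes are fixed by $H^+$.
Hence $(x^+-1)(x^--1)=0$ for $x^{\pm}\in H^{\pm}$.

Taking $x^+=t_b^{-1}t_a$ and $x^-=t_ct_e^{-1}$ proves the formula for $a,b\in\Delta^+$ and $c,e\in\Delta^-$.
By Lemma \ref{lem:conj} (3) it holds for any four mutually far vertices. In the general case choose $b'$ and $e'$ far from each other and from $a,b,c,e$.
Write $t_a-t_b=(t_a-t_{b'})-(t_b-t_{b'})$, do the same for $t_c-t_e$ with $e'$, and expand.
\end{proof}

\begin{lem}
\label{lem:local}
Every composition factor $V$ of $M$ of dimension greater than one satisfies the assumption of Corollary \ref{cor:trace}.
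\end{lem}
\begin{proof}
Put $W_{ab}=(t_a-t_b)V$. The $t_c$ with $c$ far from $a$ and $b$ preserve $W_{ab}$, and by Lemma \ref{lem:disjoint} they all act on it by the same
operator. Some $W_{ab}$ is non-zero; let $\lambda$ be an eigenvalue of the operator on it. For every pair $a,b$ let $E_{ab}\subset W_{ab}$ be the
$\lambda$-eigenspace.

Let $v\in E_{ab}$, let $x$ be any vertex, and choose $c$ far from $a$ and $b$. Then $t_xv=\lambda v+(t_x-t_c)v$. The last term lies in $W_{xc}$, and
$t_e$ multiplies it by $\lambda$ if $e$ is far from $a,b,x,c$. So it lies in $E_{xc}$. Hence the sum of all the $E_{ab}$ is invariant, and equals $V$.

Now let $x,y$ be far and let $v\in E_{ab}$. Choose $c$ and $e$ far from each other and from $a,b,x,y$. Then
$$(t_x-\lambda)(t_y-\lambda)v=(t_x-t_c)(t_y-t_e)v=0.$$
By Lemma \ref{lem:conj} (2), $(t_x-\lambda)(t_y-\lambda)=0$ for all separated $x,y$.
\end{proof}

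\begin{lem}
\label{lem:genus}
If the image of $\phi$ is not abelian, then $h=g$.
\end{lem}
\begin{proof}
The group $[G,G]$ is perfect by Proposition \ref{prop:gap}. If all composition factors of $M$ had dimension one, it would act on $M$ unipotently, hence
trivially. Its image would be a perfect subgroup of the Torelli group, hence trivial by (A3). So some factor has dimension greater than one.

Let $J=\{j\in\mathbb{Z}/d\mathbb{Z}\ ;\ 2j\neq0\}$. For $j\in J$, Corollary \ref{cor:trace} shows that $\gamma_j$ acts non-trivially on that factor.
So $\phi(\gamma_j)$ is a non-trivial mapping class of finite order, and (A1) gives
\begin{equation}
\label{eq:lef}
{\rm tr}(\gamma_j|M)\le2,\qquad j\in J.
\end{equation}
Consider the mean over $J$ of the trace of $\gamma_j$ on a composition factor. It is $1$ for a factor of dimension one, because $\gamma_j$ is a commutator.
It is $2$ for a factor with parameter $1$. For a factor with parameter $q\neq1$ it is at least $1-4/(d-2)>2/3$, because the sum of $q^j+q^{-j}$ over
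$\mathbb{Z}/d\mathbb{Z}$ is zero and $J$ omits at most two terms. By (\ref{eq:lef}), $M$ has at most two composition factors.
If one of them has parameter $1$, it is the only one, and $2h=2g$.

It remains to exclude the case where no factor has parameter $1$. The parameter of a factor is determined by the eigenvalues of $t_a$ on it.
Since $M$ is defined over $\mathbb{Q}$, all Galois conjugates of a parameter occur. So each parameter is a root of unity of degree at most two,
and $q^{12}=1$. Now $12\in J$, and $\gamma_{12}$ has trace $3$ on each factor of dimension greater than one and trace $1$ on the others.
This contradicts (\ref{eq:lef}).
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main}.}
If the image of $\phi$ is abelian we are in case (1). Otherwise $h=g$ by Lemma \ref{lem:genus}.

Take the odd rows of $\Delta$ and join consecutive ones alternately on the right and on the left. On the right we join rows $j$ and $j+2$ by replacing
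$(d-1,j)$ with $(d-1,j+1)$. On the left we join them by replacing $(1,j+2)$ with $(1,j+1)$. The resulting full subgraph is a path with at least
$(d-1)^2/2>g+2$ vertices. It gives a homomorphism from a braid group to $\Gamma_g$, whose image is not cyclic by Lemma \ref{lem:conj} (1).
By (A5) there are a chain of curves $c_a$, a sign $\epsilon$, and a class $\tau$ commuting with the $T_{c_a}$, such that
$$\phi(t_a)=\tau T_{c_a}^{\epsilon}$$
for all $a$ on the path. Conjugating by an orientation reversing diffeomorphism if necessary, we assume $\epsilon=1$.

For any vertex $w$, choose $a$ and $b$ on the path such that $a,b,w$ are mutually separated. Then $\phi(t_w)$ commutes with
$\phi(t_at_b^{-1})=T_{c_a}T_{c_b}^{-1}$. So it fixes $c_a$, and therefore commutes with $\tau$. Thus $\tau$ commutes with $\phi(G)$.
Since all generators are conjugate, $\phi(t_w)=\tau T_{c_w}$ for some curve $c_w$, for every $w\in\Delta$.

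The twists $T_{c_w}$ satisfy (R1), (R2) and (R3). Curves at adjacent vertices are distinct, since otherwise Lemma \ref{lem:conj} (1) would make the image
of $\phi$ cyclic. By (A4) the $c_w$ form a $\Delta$-system. For the same reason so do the vanishing cycles defining the twists $\rho(t_w)$.
By Proposition \ref{prop:system} the two systems differ by an element of $\Gamma_g$. The class $\tau$ fixes every $c_w$, so $\tau=1$ by the
uniqueness in the same proposition. \qed

\medskip
\noindent{\it Proof of Theorem \ref{thm:family}.}
We use the theorem of the fixed part \cite{De}. If the monodromy of $\mathcal{C}$ is finite, the Hodge structure of the fibers is constant on a finite cover,
and all fibers are isomorphic by Torelli's theorem.

Otherwise Theorem \ref{thm:main} gives an isomorphism between the integral local systems of first cohomology of $\mathcal{C}$ and of $\mathcal{F}$, which
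preserves the intersection form up to sign. These local systems are absolutely irreducible. So the flat homomorphisms between them form a Hodge structure
of rank one and weight zero, and our isomorphism respects the Hodge structures. The sign is positive by the Riemann bilinear relations.
By Torelli's theorem the two families have isomorphic fibers over every point.

The scheme of fiberwise isomorphisms from $\mathcal{C}$ to $\mathcal{F}$ is therefore finite and surjective over $\mathbb{P}(d)\setminus D$.
A general plane curve has no non-trivial automorphism, so one component of this scheme is birational onto the base.
As the base is normal, that component is a section. \qed

\section{Homomorphisms in higher genus}
We end by showing that a bound on $h$ is needed.

\begin{prop}
Let $\ell$ be a prime not dividing $d$, and let $h=1+\ell^{2g}(g-1)$. There is a non-isotrivial smooth projective family of curves of genus $h$ over
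$\mathbb{P}(d)\setminus D$ whose monodromy is infinite and factors through $\Pi(d)$. For odd $d$ one can take $\ell=2$, and then $h<2^{d^2}$.
\end{prop}
\begin{proof}
Choose integers $k,m$ with $1+kd=\ell m$. Embed a plane curve $C$ in ${\rm Pic}^{\ell m}(C)$ by
$p\mapsto\mathcal{O}_C(p)\otimes\mathcal{O}_{\mathbb{P}^2}(k)|_C$. Let $\widetilde{C}$ be its inverse image under the $\ell$-th power map
${\rm Pic}^{m}(C)\rightarrow{\rm Pic}^{\ell m}(C)$. This is a connected unramified cover of $C$ of degree $\ell^{2g}$, so it has genus $h$.
The construction works in families and is $PGL(3)$-equivariant. The rational homology of $\widetilde{C}$ has that of $C$ as a quotient,
so the monodromy is infinite.
\end{proof}

\section{Appendix}
Here are the results on mapping class groups used above. By $R$ we denote a connected oriented surface of finite type,
possibly punctured, with $\chi(R)<0$.

\medskip
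\noindent\textbf{(A1)} A finite group of mapping classes of $R$ is realized by hyperbolic isometries, and so has order at most $42|\chi(R)|$
(see \cite[Chapter 7]{FM}). A non-trivial orientation preserving isometry of $\Sigma_h$ has only fixed points of index one.
By the Lefschetz formula its trace on $H_1(\Sigma_h)$ is at most $2$.

\medskip
\noindent\textbf{(A2)} A group of mapping classes of $R$ is \textit{irreducible} if it preserves no non-empty essential multicurve.
An infinite normal subgroup of an irreducible group is irreducible and contains a pseudo-Anosov class. The centralizer of a pseudo-Anosov class
is virtually cyclic. See \cite{I}.

\medskip
\noindent\textbf{(A3)} The Torelli group, the kernel of the action of $\Gamma_h$ on homology, is residually nilpotent \cite{BL}.

\medskip
\noindent\textbf{(A4)} The Dehn twists along two distinct essential curves commute if and only if the curves are disjoint.
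They satisfy the braid relation if and only if the curves meet once. A product of powers of twists along distinct disjoint curves determines
these curves and their non-zero exponents. See \cite[Chapter 3]{FM}.

\medskip
\noindent\textbf{(A5)} (Chen and Mukherjea \cite{CM}.) Let $B_n$ be the braid group with standard generators $\sigma_1,\ldots,\sigma_{n-1}$.
Suppose $n\ge26$ and $g<n-2$, and let $\psi\colon B_n\rightarrow\Gamma_g$ have non-cyclic image. Then there are a chain of curves
$c_1,\ldots,c_{n-1}$, a sign $\epsilon$, and $\tau\in\Gamma_g$ commuting with all $T_{c_i}$, such that $\psi(\sigma_i)=\tau T_{c_i}^{\epsilon}$ for all $i$.

\end{document}
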